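# Singularities of steady three-dimensional ideal flows with smooth boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the inflow problem for the stationary Euler equations, which Alber and Seth solved for small data, has singular solutions with smooth data. The domain is a straight duct, and all the inflow and outflow data are $C^\infty$. The velocity is uniformly close to a nonzero constant and belongs to $W^{1,q}$ for every finite $q$. It is smooth except on half of a streamline, which begins at an interior point where the vorticity blows up. The solution is a limit of smooth solutions whose data converge in $C^\infty$. Hence the vorticity admits no a priori bound in terms of the data, even for flows far from stagnation.

## 1 Introduction

The velocity $v$ and pressure $p$ of an ideal fluid in steady motion through $\Omega\subset\mathbb R^3$ obey
$$(v\cdot\nabla)v+\nabla p=0,\qquad \operatorname{div}v=0\qquad\text{in }\Omega. \tag{1.1}$$
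The Bernoulli function $B=\frac12|v|^2+p$ then satisfies $\nabla B=v\times\operatorname{curl}v$. To select a rotational flow one prescribes
$$v\cdot n_{\partial\Omega}=\phi\ \text{ on }\partial\Omega,\qquad B=B_-,\quad n_{\partial\Omega}\cdot\operatorname{curl}v=\omega_-\ \text{ on }\partial\Omega_-, \tag{1.2}$$
where $\partial\Omega_-$ is the inflow set.

Alber [1] solved (1.1)–(1.2) in smooth domains, near a base flow with small vorticity and no stagnation points. Tang and Xin [18] weakened the hypotheses on the base flow, and Molinet [15] treated compressible flows and sharp edges. Seth [17] treated pipes whose ends meet the wall at right angles. Other boundary conditions are studied in [2, 6].

All of these results are perturbative. To continue the solutions to large data one needs a bound on the vorticity, and one may hope that such a bound holds as long as the flow does not stagnate. It does for planar flows, where the vorticity is constant along streamlines. It also does when $B$ is constant, since the ratio of vorticity to velocity is then constant along streamlines.

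We prove that there is no such bound in general. We work in the duct
$$\Omega=(0,1)^2\times(0,L),$$
with inflow set $\partial\Omega_-$ at $x_3=0$, outflow set $\partial\Omega_+$ at $x_3=L$ and impermeable wall $\partial\Omega_0$. We construct a flow with smooth data which enters smoothly, becomes singular at an interior point, and continues downstream as a strong solution. Irregular steady flows are of course known, for instance rough shear flows and the weak solutions of [7]. In the former the roughness enters with the data, and the latter are far less regular than our solution. To our knowledge this is the first example in which a stagnation-free steady Euler flow creates a singularity from smooth data.

The method owes much to recent work on time-dependent blow-up. The idea of an infinite sequence of layers, each amplified by the earlier ones, is due to Córdoba and Martínez-Zoroa [9]. It was applied to the forced Boussinesq system in [8] and by Alpöge and Buckmaster [3]. Unforced blow-up for the Euler equations is obtained in [16, 4, 19]; see [20] for inhomogeneous fluids. From [16] we take the idea of using an asymmetric wave profile to preserve an upper bound on the pressure Hessian, so that a two-point problem for the displacement stays coercive. We use no result from these papers.

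Three difficulties are specific to our problem.

- There is no evolution equation to solve, since (1.1) is partly elliptic in the streamwise direction.
- A steady wave must have its wave vector orthogonal to $v$. Its amplitude then obeys a scalar equation, familiar from secondary flow in bends [13] and from ballooning modes [10]. Each wave has to grow exponentially before the singular point and stop doing so afterwards, with no force to steer it.
- The waves reach $\partial\Omega_+$. Their flux must be cancelled there by boundary layers, and these must not destroy the coercivity.

Section 2 fixes notation. Section 3 states the theorem and reduces it to two problems. The *insertion problem*, solved in Section 4, is to add one wave to an exact flow. The *streamline problem*, solved in Section 5, is to choose the next wave. Section 6 provides the base flow.

## 2 Function Spaces and Lagrangian Flows

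Let $\mathbb T^2=(\mathbb R/2\mathbb Z)^2$, $I=[-L,L]$ and $\mathcal U=\mathbb T^2\times I$, with points $(a,t)$. A prime denotes $\partial_t$, and the subscript $h$ denotes the first two (horizontal) components. We write $H^iH^l=H^i(I;H^l(\mathbb T^2))$ and
$$E^l=H^1H^{l+1}\cap H^2H^l,\qquad \mathcal W^l=L^2H^{l+1}\cap H^1H^l .$$
The space $H^1H^2$ is an algebra and acts boundedly on $L^2H^2$ by multiplication.

For $K\ge2$, the symbol $O_K(Z)$ denotes a quantity bounded by $K^CZ$. Unless we say otherwise, $C$ depends only on $L$ and on the number of derivatives involved.

For a map $X:\mathcal U\to\mathbb T^2\times\mathbb R$ put
$$F=DX,\qquad v=X',\qquad H=-F''F^{-1},\qquad \omega=\operatorname{curl}(F^Tv)=\sum_i\nabla X_i'\times\nabla X_i .$$
All such maps are assumed to be smooth, to have $X-\mathrm{id}$ periodic, to commute with the reflections of the first and of the second coordinate, and to satisfy $X_3(a,L)=L$.

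**Definition 2.1.** The map $X$ is a *flow* if
$$\det F=1,\qquad\omega'=0. \tag{2.1}$$
It is a *$K$-flow* if also $\|X-\mathrm{id}\|_{C^l}\le K^{D_l}$ for all $l$, and
$$(L-t)^2H\le\tfrac18-\tfrac1K,\qquad |X-\mathrm{id}|\le\tfrac{\min(1,L)}{10}-\tfrac1K,\qquad |v-\mathbf e_3|\le\tfrac1{10}-\tfrac1K. \tag{2.2}$$
The first inequality is between quadratic forms. The numbers $D_l$ depend only on $L$ and are fixed in Section 4.4.

A $K$-flow has positive Jacobian and degree one over $\mathbb T^2\times(-0.9L,L]$, so it is invertible there. We also write $v$ for $X'\circ X^{-1}$. Since $\omega'=\operatorname{curl}(F^TX'')$, this field solves (1.1), and $H$ is the Hessian of its pressure. By symmetry it is tangent to $\partial\Omega_0$. In Lagrangian variables $B$ depends only on $a$, and for horizontal $e$,
$$\partial_eB=v\cdot F'e-v'\cdot Fe. \tag{2.3}$$
We write $\phi_+$ for the Eulerian function $v_3|_{x_3=L}$. The streamline with label $a_*=(\frac12,\frac12)$ is called the *axis*.

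## 3 Main Result

**Theorem 3.1.** *Let $L>0$, $1\le q_0<\infty$ and $\epsilon>0$. There exist a solution $(v,p)$ of (1.1), a point $x^*\in\Omega$, and a $C^1$ integral curve $\Gamma$ of $v$ from $x^*$ to $\partial\Omega_+$, with the following properties.*

*(i) $v,p\in W^{1,q}(\Omega)$ for all $q<\infty$, and $\|v-\mathbf e_3\|_{L^\infty}+\|v-\mathbf e_3\|_{W^{1,q_0}}<\epsilon$.*

*(ii) $v,p\in C^\infty(\overline\Omega\setminus\Gamma)$. The conditions (1.2) hold with $\phi=0$ on $\partial\Omega_0$, $\phi\in C^\infty(\overline{\partial\Omega_\pm})$ and $B_-,\omega_-\in C^\infty(\overline{\partial\Omega_-})$.*

*(iii) $\operatorname{curl}v$ is unbounded on the streamline leading up to $x^*$, and in every neighbourhood of every point of $\Gamma$.*

*(iv) $(v,p)$ is the limit, in every $W^{1,q}(\Omega)$ with $q<\infty$, of solutions of (1.1)–(1.2) in $C^\infty(\overline\Omega)$ whose data converge in $C^\infty$.*

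*Remark 3.2.* The solution extends by reflection to $\mathbb T^2\times(0,L)$, which has smooth boundary, so the edges play no part in the singularity. Read as a magnetic field, $v$ is a magnetohydrostatic equilibrium without nulls whose current is unbounded along half of a field line.

*Remark 3.3.* We do not claim uniqueness. The same data might also admit a different, smooth solution.

### 3.1 Waves along the Axis

A *path* is a smooth map $F:I\to SL_3(\mathbb R)$. For a path we put $v=F\mathbf e_3$ and $M=F'F^{-1}$. The path of a flow is $F(a_*,\cdot)$, and $M$ is then the velocity gradient on the axis.

We regard the plane normal to $v$ as a complex line, with $iy=|v|^{-1}v\times y$. For independent horizontal vectors $e,f$, let $y,z$ be the normal components of $Fe,Ff$. With $g=2v'/|v|^2$, define
$$A=|y|^2,\quad Q=g\cdot y,\quad \gamma=g\cdot iy,\quad \varpi=y'\cdot iy,\quad \hat{\mathbf n}=-\frac{iy}{|y|},\quad z=(r-i\nu)y .$$
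Since $v'=Mv$ and $y'-My$ is parallel to $v$, for every real $\sigma$ we have
$$Q=\frac{2\,y\cdot Mv}{|v|^2},\qquad \gamma-2\varpi\sigma=2|y|\,\hat{\mathbf n}\cdot M\Big(\sigma y-\frac v{|v|^2}\Big). \tag{3.1}$$
The amplitude equation is
$$(Ab')'=Qb. \tag{3.2}$$

Section 6 fixes a unit vector $\mathbf n_0$ with third component $\sin\vartheta_0$, where $0<\vartheta_0<\frac1{10}$. A number $\sigma$ is an *admissible slope* at $t$ if $\gamma-2\varpi\sigma\ge1/K$ and, when $t=L$, also $|y||\sigma|\le\frac14-\frac1K$. The admissible slopes form an interval.

**Definition 3.4.** A positive solution $b$ of (3.2) is a *$K$-wave* for $(F,e)$ if:

- (W1) $\|F\|_{C^5}$, $|e|^{\pm1}$, $b$ and $|b'|/b$ are at most $K$, and $b(s)\le Kb(t)$ for $s\le t$.
- (W2) $b'/b$ is admissible on $I$.
- (W3) $|\hat{\mathbf n}(L)-\mathbf n_0|\le\vartheta_0/100-1/K$.

It has a *peak* at $t_*$ if:

- (P1) $|t_*-L/2|\le L/4-1/K$, $b(t_*)=1$, and $1-b(t)\ge(t-t_*)^2/K$ on $I$.
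- (P2) $b'/b+\chi$ is admissible for $t>t_*$, where $\chi=(1-b)\mathcal I'/\mathcal I$ and $\mathcal I(t)=\int_{t_*}^t(Ab^2)^{-1}$.

The *tilt* of the peak is $\varepsilon=-Q(t_*)/(2\gamma(t_*))$.

By (W2) and (P1), $\varepsilon\ge K^{-C}$.

Let $\Lambda>0$ and $\nu>0$, and let $m$ be the horizontal vector with $m\cdot e=0$, $m\cdot f=1$. Choose a function $d$ such that
$$\mathbf w:=b'Fe+d'v=b'y-bv/|v|^2 .$$
The *shear* of $F$ by $(e,f,b,\Lambda)$ is the path $F^+=F+\Lambda(bFe+dv)\otimes m$. It has the same $v$ and $y$ as $F$, and
$$z^+=z+\Lambda by,\qquad M^+=M+\Lambda\,\mathbf w\otimes\mathbf n,\qquad \mathbf n:=F^{-T}m=\frac{\hat{\mathbf n}}{\nu|y|}. \tag{3.3}$$

The boundary layers will change $M$ by a large amount, but with a good sign. A matrix $M^\flat$ is *favourable* if $\mathbf u\cdot M^\flat W\ge0$ whenever
$$|\mathbf u|=1,\qquad|\mathbf u-\mathbf n_0|\le\vartheta_0/100,\qquad W\perp\mathbf u,\qquad W_3\le-|W|/2 .$$
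Such matrices form a convex cone. A path $\tilde F$ is *$\varrho$-close* to $F$ if the following hold on $I$:

- The velocities, and the normal components of the first two columns, differ by at most $\varrho$.
- $|\tilde M-M-M^\flat|\le\varrho$, where $M^\flat(t)$ is favourable, vanishes for $t<L-\varrho$, and satisfies $\int|M^\flat|\le\varrho$.

**Lemma 3.5.** *Let $b$ be a $K$-wave for $(F,e)$.*

*(i) The propagator from $s$ to $t\ge s$ of the first order system for $(b,Ab')$ is $O_K(b(t)/b(s))$.*

*(ii) Let the path $\tilde F$ of a $\tilde K$-flow be $\varrho$-close to $F$, and let $|\tilde e-e|\le\varrho\le K^{-C}$ with $C$ large. Then $(\tilde F,\tilde e)$ has a $(K\tilde K)^C$-wave $\tilde b$ with $|\tilde b-b|+|\tilde b'-b'|=O_K(\varrho b)$. If $b$ has a peak, then $\tilde b$ can be chosen to have one, with position and tilt changed by $O_K(\varrho)$.*

*Proof.* The general solution of (3.2) is $b(t)\big(c_1+c_2\int_s^t(Ab^2)^{-1}\big)$. For data of unit size at $s$ we have $c_1=O_K(1/b(s))$ and $c_2=O_K(b(s))$. By (W1) the integral is $O_K(b(s)^{-2})$. This gives (i).

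By (3.1), the coefficients of the two systems differ by $O_K(\varrho)$ in $L^1(I)$. Take the same initial values at $-L$. Duhamel's formula, (i) and Grönwall's inequality give the estimate for $\tilde b$.

Near a peak, $\tilde Q\le-K^{-C}$, so $\tilde A\tilde b'$ decreases at a definite rate. This gives (P1) for $\tilde b/\max\tilde b$, and the assertions about position and tilt. Both $\chi$ and $\tilde\chi$ are $O_K(\varrho^{1/4})$ within distance $\varrho^{1/4}$ of the peak, and they differ by $O_K(\varrho^{1/2})$ further downstream.

It remains to check that $M^\flat$ does not spoil admissibility. On its support, the slopes in (W2) and (P2) satisfy $|\tilde y||\sigma|\le\frac14$. By (2.2), the vector $W=\sigma\tilde y-\tilde v/|\tilde v|^2$ then has $W_3\le-|W|/2$. By (W3), the contribution of $M^\flat$ to the second expression in (3.1) is nonnegative. ∎

### 3.2 Proof of the Main Result

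The next two theorems solve the insertion problem and the streamline problem. By *tubes of radius $\ell$* we mean $\{|a-a_*|\le\ell\}$ and its three mirror images.

**Theorem 3.6.** *For every integer $n\ge4$ there is $P=P(n,L,\vartheta_0)$ with the following property. Let $X$ be a $K$-flow, let $\partial_eB(a_*)=1$, and let $b$ be a $K$-wave for its path and $e$. Let $|f|=1$, $\nu\ge1/K$ and $0<\Lambda\le K$. Then there is a $K^P$-flow $\tilde X$ such that:*

*(i) $\tilde X-X$ and $\tilde X'-X'$ have norm at most $K^{-n}$ in $C^0\cap W^{1,n}$, and in $C^n$ outside the tubes of radius $K^{-n}$. Also $\|\tilde\phi_+-\phi_+\|_{C^n}\le K^{-n}$.*

*(ii) If $b\le K^{-P}$ on $[-L,t^-]$, where $0\le t^-\le3L/4$, then the Eulerian velocities differ by at most $K^{-n}$ in $C^n$ on $X(\mathbb T^2\times[-L/2,t^-])$.*

*(iii) The path of $\tilde X$ is $K^{-n}$-close to the shear of the path of $X$ by $(e,f,b,\Lambda)$, and $|\nabla_a(\tilde B-B)(a_*)|\le K^{-n}$.*

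**Theorem 3.7.** *There are $C,c_0>0$, depending only on $L$, with the following property. Let $b$ be a $K$-wave for $(F,e)$ with a peak $t_*$ of tilt $\varepsilon$. Let $|f|=1$, $\nu\ge1/K$ and $0<\tau\le K^{-C}$.*

*In each of the two cases below there are $\Lambda_1\in[\tau^{-3/2},\tau^{-C}]$, $e^1\in e+\mathbb Rf$ and a $\tau^{-C}$-wave $b_1$ for $(F_1,e^1)$, where $F_1$ is the shear of $F$ by $(e,f,b,\Lambda_1)$.*

*(I) If $\varepsilon$ is below a threshold depending only on $L$, one can arrange that $b_1$ has a peak of tilt at most $2\varepsilon/3$, and that*
$$b_1\le\tau^{-1}\exp(-\tfrac12\varepsilon^{-c_0})\quad\text{on }[-L,t_*].$$

*(II) Let $\delta_*>0$. If $\varepsilon$ is below a threshold depending only on $L$ and $\delta_*$, one can arrange the following. There are $\Lambda_2\in(0,\tau^{-C}]$, $e^2\in e+\mathbb Rf$ and a $\tau^{-C}$-wave $b_2$ for $(F_2,e^2)$, where $F_2$ is the shear of $F_1$ by $(e^1,f,b_1,\Lambda_2)$. The wave $b_2$ has a peak of tilt at most $\delta_*\varepsilon$, and $b_1,b_2\le\tau^{-1}b$ on $[-L,t_*]$.*

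*In both cases the new peak lies to the right of $t_*+\tau^2$.*

Case (I) makes the next wave exponentially small upstream. Case (II) makes that exponent grow faster than the logarithms of the frequencies.

*Proof of Theorem 3.1.* **One step.** Suppose we have a $K$-flow, a vector $e$ with $\partial_eB(a_*)=1$, and a $K$-wave with a peak. Choose a unit vector $f$ with $\partial_fB(a_*)=0$ and $\nu>0$. We have $A\nu=|e\times f|/|v|$ and $|e\times f|=|\nabla_aB(a_*)|^{-1}$. Hence $\nu\ge1/K$ once $K$ is replaced by a fixed power of itself.

Apply Theorem 3.7 with $\tau$ a fixed, large negative power of $K$, and put $\hat K=\tau^{-C}$. Note that $\partial_{e^i}B(a_*)=1$. Theorem 3.6, applied with the constant $\hat K$, gives a flow whose path is $\hat K^{-n}$-close to $F_1$. Rescale $e^1$ by a factor $1+O_{\hat K}(\hat K^{-n})$ to restore its normalization. If $n\ge n_0(L)$, Lemma 3.5 turns $b_1$ into a wave for this flow.

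In case (II) we insert this wave as well. By (3.3), the resulting path is $O_{\hat K}(\hat K^{-n})$-close to $F_2$, so Lemma 3.5 applies to $b_2$.

We call this a step of type I or II at *level* $n$. It reproduces its hypotheses with $K$ replaced by $K^{P_n}$. We take $P_n$ increasing in $n$ and larger than $n$ and $P(n,L,\vartheta_0)$. It is essential that $P_n$ does not depend on $\delta_*$.

**Iteration.** A *cycle* at level $n$ is a step of type II followed by a step of type I. We take $\delta_*$ so small that a cycle multiplies the tilt by at most $(2P_n^2)^{-1/c_0}$. A cycle multiplies $\log K$ by $P_n^2$, so it at least doubles
$$R=\varepsilon^{-c_0}/\log K.$$

Start from the flow of Proposition 6.1, with $K$ large and at a level $n\ge\max(n_0,3q_0,4)$. Make steps of type I until the tilt is small enough for a cycle at this level. Then make cycles at levels $n_j$. Let $X_j$, $K_j$, $R_j$ denote the flow and its constants before the $j$th cycle.

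Whatever the levels, the tilts decrease at least geometrically and $R_j\ge2^{j-1}R_1$. We can therefore let $n_j$ increase to infinity so slowly that all thresholds are respected and $R_j/P_{n_{j+1}}^6\to\infty$.

Let $t_j$ be the peak of the wave inserted in the type I step of cycle $j$. The $t_j$ increase strictly to some $t_\infty\in[L/4,3L/4]$. The wave produced by cycle $j$ is at most $K_{j+1}K_j^{-R_j/2}$ on $[-L,t_j]$. By (II), for large $j$, all three waves inserted in cycle $j+1$ satisfy
$$b\le K_{j+2}^{-P_{n_{j+1}}}\quad\text{on }[-L,t_j]. \tag{3.4}$$
Thus Theorem 3.6(ii) applies to them with $t^-=t_j$.

**The limit.** By Theorem 3.6(i), $X_j\to X$ and $X_j'\to X'$ uniformly and in every $W^{1,q}$. The maps preserve volume, and $F^{-1}$ is quadratic in $F$. Hence the inverse maps and the Eulerian velocities $v_j$ are bounded in every $W^{1,q}$. Along a subsequence they converge uniformly, to $X^{-1}$ and to $v=X'\circ X^{-1}$.

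Put $x^*=X(a_*,t_\infty)$ and $\Gamma=X(a_*,[t_\infty,L])$. Away from the axis, $v_j\to v$ in $C^\infty$ by Theorem 3.6(i). Near the part $t<t_\infty$ of the axis the same holds by Theorem 3.6(ii). So $v_j\to v$ in $C^\infty_{\rm loc}(\overline\Omega\setminus\Gamma)$, and therefore in every $W^{1,q}$. The pressures, normalized to have mean zero, converge likewise. The outflow fluxes converge in $C^\infty$ by Theorem 3.6(i).

This proves (ii) and (iv). The smallness in (i) follows from Theorem 3.6(i) and $\|\nabla v\|_{L^q}\le C\|F'\|_{L^{3q}}\|F\|^2_{L^{3q}}$, if the base flow is close to the identity and the initial $K$ is large.

For (iii), consider the type I step of cycle $j$. Up to negligible errors, the Eulerian gradient $\nabla B$ of $X_{j+1}$ on the axis is the normal vector with $\nabla B\cdot y=1$ and $\nabla B\cdot z^+=0$. Its length is $|z^+|/(A\nu)$. Since $b\ge1/K$ after the peak and $\Lambda_1\ge\tau^{-3/2}$, we get
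$$|\nabla B|\ge K_j\quad\text{on }X_{j+1}(a_*,[t_j,L]). \tag{3.5}$$

By (3.3) and (3.4), all later insertions together change $\nabla B$ at $t=t_j$ by $O_{K_{j+1}}(K_{j+1}^{-n_j})$. This tends to zero, so the limit flow has $|\nabla B(X(a_*,t_j))|\to\infty$.

Finally, (3.5) holds with $K_j/2$ for labels at distance $K_{j+1}^{-C}$ from $a_*$. For large $j$ these labels lie outside all later tubes, so the bound persists in the limit with $K_j/4$. As $\nabla B=v\times\operatorname{curl}v$, this proves (iii). ∎

## 4 Insertion Problem

Here we prove Theorem 3.6.

### 4.1 Auxiliary Results

In this subsection $X$ need not be a flow. We assume
$$\|X-\mathrm{id}\|_{C^l}\le K^{d_l}\ \text{ for all }l,\qquad\det F\ge\tfrac12,\qquad(L-t)^2H\le\tfrac15, \tag{4.1}$$
and exponents may depend on the sequence $(d_l)$. Modulo a gradient, the variation of $F^Tv$ under the displacement $F\zeta$ is
$$\mathcal M\zeta=F^T(F\zeta)'-F'^TF\zeta .$$

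**Lemma 4.1.** *There is a linear map $\mathcal R$, respecting the symmetries, such that $\zeta=\mathcal R(u,\mathsf g)$ solves*
$$\big(\operatorname{curl}(\mathcal M\zeta-u)\big)'=0,\qquad\operatorname{div}\zeta=\mathsf g,\qquad\zeta_3(\cdot,L)=0.$$
*Its norm from $\mathcal W^l\times H^1H^l$ to $E^l$ is $O_K(1)$, and*
$$\partial_a^\beta\zeta=\mathcal R\big(\partial_a^\beta u-[\partial_a^\beta,\mathcal M]\zeta,\ \partial_a^\beta\mathsf g\big). \tag{4.2}$$
*For smooth data, $\|\zeta\|_{C^l}=O_K(\|(u,\mathsf g)\|_{C^{l'}})$, where $l'$ depends only on $l$.*

*Proof.* Let $\bar{\mathsf g}$ be the mean of $\mathsf g$, and let $\Delta_N$ be the Neumann Laplacian. Put
$$\zeta^0=\nabla\Delta_N^{-1}(\mathsf g-\bar{\mathsf g})+\bar{\mathsf g}(t-L)\mathbf e_3.$$
A cosine expansion in $t$ shows that $\mathsf g\mapsto\zeta^0$ is bounded from $H^1H^l$ to $E^l$. Since $\mathcal M$ maps $E^l$ to $\mathcal W^l$, we may subtract $\zeta^0$ and assume $\mathsf g=0$.

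Let $\mathcal H$ be the space of divergence-free fields in $H_0^1(I;L^2)$. For $\zeta,\psi\in\mathcal H$, an integration by parts gives
$$\int\mathcal M\zeta\cdot\psi'=\int(F\zeta)'\cdot(F\psi)'-F\zeta\cdot HF\psi .$$
This is the form of the energy principle [5]. It is coercive by (4.1) and Hardy's inequality $\int|\xi|^2(L-t)^{-2}\le4\int|\xi'|^2$.

The Lax–Milgram lemma gives a unique $\zeta\in\mathcal H$ such that $W=\mathcal M\zeta-u$ is orthogonal to $\psi'$ for all $\psi\in\mathcal H$. Taking $\psi$ to be the curl of a test field gives $(\operatorname{curl}W)'=0$. The space $\mathcal H$ is invariant under translations in $a$, so difference quotients give the bound in $H^1H^{l+1}$ and (4.2).

The function $W_h'-\nabla_aW_3$ is independent of $t$. Integrating it against a bump function of $t$ bounds it in $H^l$. This bounds $(F^TF\zeta'')_h$ in $L^2H^l$, and $\zeta_3''=-\operatorname{div}_a\zeta_h'$ is bounded there too. The upper $2\times2$ block of $F^TF$ has inverse $O_K(1)$, so we can solve for $\zeta''$. This gives the bound in $E^l$. Differentiating the formula for $\zeta''$ gives the last assertion. ∎

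As in [11], the Lagrangian form of the equations loses no derivatives.

**Lemma 4.2.** *Assume (4.1), and let $\mathsf r=\|\det F-1\|_{C^4}+\|\omega'\|_{C^3}$. If $\mathsf r\le K^{-C}$ with $C$ large, there is a flow $\tilde X$ with $\|\tilde X-X\|_{C^l}=O_K(\mathsf r^{3/4})$ for every $l$.*

*Proof.* Let $\mathbb P$ be the $L^2$ projection onto the orthogonal complement of the curl-free fields. It commutes with $\partial_a$, preserves the curl, and satisfies $\|\mathbb Pu\|_{H^1}\le C\|\operatorname{curl}u\|_{L^2}$.

Put $u_0=\int_0^t\mathbb P\big((F^Tv)'\big)$ and $\xi=F\zeta$. By the Piola identity, $X+\xi$ solves (2.1) if
$$\zeta=\mathcal R\Big(-u_0-\mathbb P(D\xi^T\xi'),\ \ 1-\det F-\operatorname{div}\big((\det F-1)\zeta\big)-\mathcal N(D\xi)\Big).$$
Here $\mathcal N$ collects the quadratic and cubic terms of $\det(F+D\xi)$.

For $\xi\in E^2$ we have $D\xi\in H^1H^2$ and
$$\operatorname{curl}(D\xi^T\xi')=\sum_i\nabla\xi_i'\times\nabla\xi_i\in L^2H^2.$$
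So the nonlinear terms are bounded multilinear maps from $E^2$ to $\mathcal W^2\times H^1H^2$. The Picard iterates $\zeta_j$ starting from zero therefore converge in a ball of radius $O_K(\mathsf r)$ in $E^2$.

Apply (4.2) with $|\beta|=l-2$. The terms in which all derivatives fall on one factor $\zeta_j$ have small coefficients, independently of $l$. Hence
$$\|\partial_a^\beta\zeta_{j+1}\|_{E^2}\le\tfrac12\|\partial_a^\beta\zeta_j\|_{E^2}+O_K\big(1+\sup_i\|\zeta_i\|^3_{E^{l-1}}\big).$$
By induction on $l$, the limit is $O_K(1)$ in every $E^l$.

For $\tilde X=X+\xi$, the quantities (2.3) are components of $\tilde\omega$. They are thus independent of $t$, and smooth in $a$. Together with $(\det\tilde F)'=0$, they determine the inner products of $\tilde X''$ with $\partial_1\tilde X$, $\partial_2\tilde X$ and $\partial_1\tilde X\times\partial_2\tilde X$. The resulting formula for $\tilde X''$ contains at most one $t$-derivative of $\tilde X$. It follows that all derivatives of $\tilde X$ are $O_K(1)$, and interpolation with $\|\xi\|_{C^0}=O_K(\mathsf r)$ gives the estimate.

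Finally, the symmetries are preserved, and $\xi_3=v_3\zeta_3=0$ at $t=L$. ∎

### 4.2 Interior Expansion

We now assume the hypotheses of Theorem 3.6, and exponents may depend on $\vartheta_0$. Given $n$, we shall choose in turn:

1. a radius $\ell$, which is a large negative power of $K$;
2. an order of truncation $N$;
3. a frequency $k$, which is a large power of $1/\ell$.

Exponents in $O_K$ do not depend on these choices. We write $O_\ell(Z)$ for a quantity bounded by $\ell^{-C}Z$, where $C$ may depend on $N$. We describe the construction in one tube; the other three are obtained by reflection.

**The profile.** With $\delta_0=\ell^{\pi/\vartheta_0}$, define for $\operatorname{Im}\zeta\ge0$
$$\Psi(\zeta)=\frac{e^{i(\vartheta_0-\pi/2)}}{\sin\vartheta_0}\Big(\frac{\delta_0}{1+\delta_0-e^{i\zeta}}\Big)^{\vartheta_0/\pi}.$$
Then $|\Psi|\le1/\sin\vartheta_0$, $\operatorname{Re}\Psi(0)=1$, $\Psi(i\infty)=O_K(\ell)$, and
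$$|\arg\Psi-(\vartheta_0-\pi/2)|\le\vartheta_0/2. \tag{4.3}$$
In particular $\operatorname{Re}\Psi>0$. Let $\Phi$ be the periodic primitive of $\Psi-\Psi(i\infty)$ that vanishes at $i\infty$.

**The hierarchy.** We seek a formal series
$$\mathbf X=X+\sum_{j\ge1}k^{-j}\xi_j(a,t,\theta),$$
$2\pi$-periodic in $\theta$, which solves (2.1) with $\nabla$ replaced by $\nabla+km\partial_\theta$. Eventually $\theta=k\,m\cdot(a-a_*)$. A bar denotes the mean in $\theta$, and a star the remainder.

Let $J_j$ and $\omega_j$ be the coefficients of $k^{-j}$ in the determinant minus one and in $\omega$. We require
$$J_j=0,\qquad\omega_j^*=0,\qquad\bar\omega_j'=0 .$$
Since $m\times m=0$, no term contains two $\theta$-derivatives. So $\xi_{j+1}$ enters $J_j$ and $\omega_j$ only through
$$\mathbf n\cdot\partial_\theta\xi_{j+1}\qquad\text{and}\qquad m\times\partial_\theta(F^T\xi_{j+1}'-F'^T\xi_{j+1}), \tag{4.4}$$
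where $\mathbf n=F^{-T}m$.

For $j=0$ these expressions must vanish. Let $\psi$ be a cutoff with $0\le\psi\le1$ and $\psi(0)=1$, supported in the unit disc. We take
$$\xi_1^*=\Lambda\,\psi\Big(\frac{a-a_*}\ell\Big)\operatorname{Re}\Phi(\theta)\,\Xi,\qquad\Xi=\mathsf b\,Fe+\mathsf d\,v .$$
Put $\mathbf w=\mathsf b'Fe+\mathsf d'v$. By (2.3), the expressions (4.4) vanish if
$$\mathbf w\cdot Fe=(\partial_eB)\,\mathsf d,\qquad\mathbf w\cdot v=-(\partial_eB)\,\mathsf b. \tag{4.5}$$

On the axis write $Fe=y+\upsilon v$. There (4.5) reads
$$\mathsf d=A\mathsf b'-\upsilon\mathsf b,\qquad\mathsf d'=-\upsilon\mathsf b'-\mathsf b/|v|^2,$$
while (2.3) gives $\upsilon'=|v|^{-2}+Q$. So on the axis (4.5) is equivalent to (3.2).

We solve (4.5) for each label in the tube, with the initial values at $t=-L$ that correspond to $b$. The coefficients differ from those on the axis by $O_K(\ell)$. As in Lemma 3.5, the propagator is $O_K(b(t)/b(s))$, and the solution differs from that on the axis by $O_K(\ell b)$.

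By (4.5), $F^T\Xi'-F'^T\Xi$ is parallel to $m$. Differentiating in $t$ gives $\Xi''+H\Xi=\Pi\,\mathbf n$ for a scalar $\Pi$. Expanding $\Xi''$ gives $\Pi|\mathbf n|^2=2\,\mathbf n\cdot F'F^{-1}\mathbf w$. By (3.1) and (W2), $\Pi\ge K^{-C}b$ on the axis. Hence, for small $\ell$,
$$\Xi''+H\Xi=\Pi\,\mathbf n\quad\text{with }\Pi\ge0\text{ in the tube}. \tag{4.6}$$

**Higher orders.** Suppose that $\xi_1,\dots,\xi_{j-1}$ and $\xi_j^*$ are known. Products of $\bar\xi_j$ with $\partial_\theta\xi_1$ have mean zero. The equations $\bar J_j=0$ and $\bar\omega_j'=0$ are therefore those of Lemma 4.1 for $\zeta=F^{-1}\bar\xi_j$, with known data. This defines $\bar\xi_j$.

Next, $J_j^*=0$ determines $\mathbf n\cdot\xi_{j+1}^*$. The formal vorticity is divergence-free, so $m\cdot\partial_\theta\omega_j=-\operatorname{div}\omega_{j-1}$. Thus $m\cdot\omega_j^*=0$ holds automatically. The other two components of $\omega_j^*=0$ form the system (4.5), with a known source, for the components of $\xi^*_{j+1}$ along $Fe$ and $v$. We solve it with zero initial values.

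By induction, $\xi_j^*$ is supported in the tubes, and for every $\beta$
$$\partial^\beta\xi_j^*=O_\ell(b),\qquad\partial^\beta\bar\xi_j=O_\ell(1). \tag{4.7}$$
Indeed, every term of an oscillating source contains a starred factor, and $b\le K$. So the source is $O_\ell(b)$, and Duhamel's formula preserves this bound. Derivatives in $a$ are treated in the same way. This use of the leading mode as a weight is in the spirit of [12].

### 4.3 The Outflow Layer

Put $\varsigma=k(t-L)\le0$. A *layer profile* is a smooth function of $(a,\theta,\varsigma)$, periodic in $\theta$ and supported in the tube, whose derivatives times arbitrary powers of $\varsigma$ are $O_\ell(1)$.

We seek layer profiles $\eta_j$ and functions $T_j(a,\theta)$, $\phi_j(x_h)$ such that
$$\hat{\mathbf X}=\mathbf X(a,t+\mathbf T,\theta)+\sum_{j\ge2}k^{-j}\eta_j,\qquad\mathbf T=\sum_{j\ge1}k^{-j}T_j,$$
solves (2.1) formally and satisfies
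$$\hat{\mathbf X}_3=L,\qquad\hat{\mathbf X}_3'=\Big(\phi_++\sum_{j\ge1}k^{-j}\phi_j\Big)(\hat{\mathbf X}_h)\qquad\text{at }t=L. \tag{4.8}$$
Compositions are expanded by Taylor's formula. The point of (4.8) is that the $\phi_j$ do not oscillate.

A shift of $t$ by a function of the label preserves (2.1), so the first term of $\hat{\mathbf X}$ is a formal solution. Every other term in the determinant and in $\omega$ contains some $\eta_j$. We expand its remaining factors in powers of $t-L=\varsigma/k$. This gives two series of layer profiles, which we require to vanish.

At order $k^{-j}$, the first condition in (4.8) determines $v_3T_j$ from $T_1,\dots,T_{j-1}$ and $\eta_2,\dots,\eta_j$. The leading term of $D\hat{\mathbf X}$ at $t=L$ is
$$F_L=F+\partial_\theta(\xi_1+T_1v)\otimes m .$$
It satisfies $\det F_L=1$, $F_L^T\mathbf n=m$ and $F_L^T\mathbf e_3=v_3\mathbf e_3$. The fast part of the Eulerian gradient is therefore
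$$\tilde\nabla=\mathbf n\,\partial_\theta+v_3^{-1}\mathbf e_3\,\partial_\varsigma,$$
whose coefficients depend only on $a$.

The profile $\eta_{j+1}$ first appears in the determinant at order $k^{-j}$, as $\tilde\nabla\cdot\eta_{j+1}$. It first appears in $\omega$ at order $k^{1-j}$, as $F_L^{-1}\tilde\nabla\times\partial_\varsigma\eta_{j+1}$. The other layer terms of these orders involve only $T_i$ and $\eta_i$ with $i\le j$. So $w=\partial_\varsigma\eta_{j+1}$ must solve
$$\tilde\nabla\cdot w=\mathsf g,\qquad\tilde\nabla\times w=\mathsf f, \tag{4.9}$$
with known layer profiles $\mathsf f,\mathsf g$. The layer part of $\omega$ is divergence-free and its earlier coefficients vanish, so $\tilde\nabla\cdot\mathsf f=0$. The starred part of the second condition in (4.8), at order $k^{-j}$, prescribes $w_3^*$ at $\varsigma=0$.

Introduce
$$\zeta=\theta-v_3(\mathbf n_3+i|\mathbf n_h|)\varsigma,\qquad\mathbf c=\frac{\mathbf n_h}{|\mathbf n_h|}-i\mathbf e_3,$$
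so that $\operatorname{Im}\zeta\ge0$ and $\tilde\nabla\zeta=|\mathbf n_h|\mathbf c$. In this variable (4.9) is a standard div-curl system on a half cylinder. We solve it by Fourier series in $\operatorname{Re}\zeta$.

Each mode $l\ne0$ has a unique decaying solution with the prescribed value of $w_3$, given by integration against the kernel $e^{-|l||\cdot|}$. The zero mode is found by integrating from infinity. Hence $w$ and $\eta_{j+1}=\int_{-\infty}^\varsigma w$ are layer profiles. The mean of the second condition in (4.8) then defines $\phi_j$, and the induction closes.

For $j=1$ we have $\mathsf f=0$, $\mathsf g=0$ and $w_3^*=-\Lambda\psi\,\mathbf w_3\operatorname{Re}\Phi$, because $\mathbf w=\Xi'-(\Xi\cdot\nabla)v$. Thus
$$\partial_\varsigma\eta_2=\Lambda\psi\,\mathbf w_3(a,L)\operatorname{Re}\big(-i\Phi(\zeta)\mathbf c\big).$$
On the axis, the gradient of this velocity is $M^\sharp+O_K(\ell)$, where
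$$M^\sharp=\Lambda\,\mathbf w_3|\mathbf n_h|\operatorname{Re}\big(-i\Psi(\zeta)\,\mathbf c\otimes\mathbf c\big).$$

**Lemma 4.3.** *The matrix $M^\sharp$ is favourable.*

*Proof.* By (W2), $\mathbf w_3<0$. Write $\hat{\mathbf n}_3(L)=\sin\vartheta$, so that $|\vartheta-\vartheta_0|\le\vartheta_0/50$. For any real vector $W$,
$$\mathbf c\cdot\hat{\mathbf n}=e^{-i\vartheta},\qquad\cos\vartheta\ \mathbf c\cdot W=-iW_3e^{-i\vartheta}+\hat{\mathbf n}\cdot W .$$
Let $\mathbf u,W$ be as in the definition of favourable, with $W\neq0$. Then $|\mathbf u-\hat{\mathbf n}|\le\vartheta_0/50$ and $|\hat{\mathbf n}\cdot W|\le\vartheta_0|W_3|/25$. Hence $\mathbf u\cdot M^\sharp W$ is a positive multiple of $\operatorname{Re}(-\Psi e^{-2i\vartheta_0+i\vartheta_1})$ for some $|\vartheta_1|\le\vartheta_0/4$. By (4.3), the argument of this number lies in $(0,\pi/2)$. ∎

This is where we need an oblique exit. For $\vartheta_0=0$ the lemma would require $\operatorname{Re}\Psi\le0$, whereas the Hessian estimate below requires $\operatorname{Re}\Psi\ge0$.

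### 4.4 Estimates

Truncate $\hat{\mathbf X}$ at order $k^{-N}$ and substitute for $\theta$ and $\varsigma$. Call the result $X^{\rm ap}$. We take $k$ so large that each of the finitely many constants $O_\ell(1)$ that we use is at most $k^{1/4}$. Then:

- $X^{\rm ap}_3(a,L)=L$.
- The residual $\mathsf r$ of Lemma 4.2 and the error in (4.8) are at most $k^{10-N}$.
- $\|X^{\rm ap}-\mathrm{id}\|_{C^l}\le k^{l+1}$ for $l\le3N$.

Put $S=\Lambda\psi\,\partial_\theta\operatorname{Re}\Phi$ and $\hat\Xi=\Xi-(\Xi_3/v_3)|_{t=L}\,v$. Then $S=O_K(1)$ and $S\ge-O_K(\ell)$, and $\hat\Xi$ also satisfies (4.6). With $\hat F=F+S\,\hat\Xi\otimes m$ we have
$$\begin{aligned}F^{\rm ap}&=\hat F+O_\ell(k^{-1}),\\ (F^{\rm ap})'(F^{\rm ap})^{-1}&=\hat F'\hat F^{-1}+\tilde\nabla\partial_\varsigma\eta_2+O_\ell(k^{-1}),\\ (F^{\rm ap})''&=\hat F''+O_\ell\big(k^{-1}(L-t)^{-2}\big).\end{aligned}\tag{4.10}$$
The last line uses $k\varsigma^{-2}=k^{-1}(L-t)^{-2}$. Since $\mathbf n\cdot\hat\Xi=0$, we have $\hat F^{-1}=F^{-1}(\mathrm{Id}-S\hat\Xi\otimes\mathbf n)$. By (4.6),
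$$-\hat F''\hat F^{-1}=H-S\,\Pi\,\mathbf n\otimes\mathbf n\le H+O_K(\ell).$$
Thus $X^{\rm ap}$ satisfies (2.2) with $2K$ in place of $K$.

Next we smooth $X^{\rm ap}-\mathrm{id}$ at frequency $k^2$, using a Seeley extension in $t$ and an even kernel with vanishing moments. We restore $X_3(a,L)=L$ by subtracting a function of $a$. This changes $X^{\rm ap}$ by $O(k^{2l+1-3N})$ in $C^l$ for $l\le3N$.

The result satisfies (4.1) with $k$ in place of $K$, for a sequence $d_l\ge2l$ that depends only on $L$. If $N$ is large in terms of $n$, Lemma 4.2 gives a flow $\tilde X$ with
$$\|\tilde X-X^{\rm ap}\|_{C^{n+3}}\le k^{-N/2},\qquad\|\tilde X-\mathrm{id}\|_{C^l}\le k^{D_l}\ \text{ for all }l.$$
The $D_l$ are determined by $(d_l)$ and $L$ alone, and they are the numbers in Definition 2.1. So $\tilde X$ is a $k$-flow.

*Proof of (i).* The leading terms of $D(\tilde X-X)$ and $D(\tilde X'-X')$ are $O_K(1)$ and are supported in the tubes. Their $L^n$ norms are $O_K(\ell^{2/n})$. All other terms are $O_\ell(k^{-1})$. Outside the tubes nothing oscillates, so this bound holds there in $C^n$.

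The function $\tilde\phi_+-\phi_+-\sum_{j<N}k^{-j}\phi_j$ is $O(k^{1-N/2})$. Its $C^{2n}$ norm is at most a power of $k$ that does not depend on $N$. Interpolation and $\|\phi_j\|_{C^n}=O_\ell(1)$ give the bound on the flux.

*Proof of (ii).* Let $T(a)$ be the truncation of $\mathbf T$. The map $\tilde X(a,t-T(a))$ is another Lagrangian parametrization of the same Eulerian flow. Away from $t=\pm L$, it agrees in $C^{n+2}$ with the truncation of $\mathbf X$ up to $O(k^{-1})$.

Take $P$ so large that $K^{-P}\le k^{-n-3}$. By (4.7) and (W1), this map is within $k^{-1/2}$ of $X$ in $C^{n+2}$ for $-3L/4\le t\le t^-+\min(1/K,L/8)$. The inverse function theorem gives (ii).

*Proof of (iii).* On the axis, $S=\Lambda+O_K(\ell)$. Take $M^\flat=M^\sharp$ for $t\ge L-k^{-1/2}$ and $M^\flat=0$ otherwise. Closeness then follows from (4.10) and Lemma 4.3.

By (2.3), $\nabla_aB$ is given by $\omega_h$. The interior expansion changes $\omega_h$ by $O_\ell(k^{-1})$, and neither the shift nor the layer changes it. ∎

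## 5 Streamline Problem

Here we prove Theorem 3.7. Near a peak, a strong shear produces a universal configuration, which we study first.

### 5.1 A Model Problem

In this subsection primes denote $d/dx$, and $\langle x\rangle=(1+x^2)^{1/2}$. Given $0<\alpha<\frac14$ and $\lambda,\kappa>0$, put
$$Y_1=x^2+\alpha,\quad G_1=1,\qquad G_2=1+\kappa\lambda b_1^0,\quad Y_2=G_2Y_1+\kappa .$$
Here, for $i=1,2$,
$$V_i=\frac{Y_i''-2}{Y_i}+\frac{G_i}{Y_i^2},\qquad(\beta_i^0)''=V_i\beta_i^0,\quad\beta_i^0(-\infty)=1,\qquad b_i^0=\frac{\beta_i^0}{Y_i},\qquad\rho_i^0=\frac{(\beta_i^0)'}{\beta_i^0}.$$
It follows that
$$\big(Y_i^2(b_i^0)'\big)'=(G_i-2Y_i)\,b_i^0. \tag{5.1}$$

For $i=1$ everything is explicit. Let $\mu=\sqrt{1-\alpha}$, $s(x)=\mu\int_{-\infty}^xY_1^{-1}$ and $c=\mu\coth s$. Then $c$ is decreasing, $c>\mu$, and
$$\beta_1^0=\frac{Y_1^{1/2}\sinh s}{\mu},\qquad\rho_1^0=\frac{x+c}{Y_1},\qquad\frac{(b_1^0)'}{b_1^0}=\frac{c-x}{Y_1}. \tag{5.2}$$
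So $b_1^0$ has exactly one critical point $x_*$. As $\alpha\to0$,
$$x_*\to1,\qquad1-\frac{G_1}{2Y_1}(x_*)\to\frac12,\qquad\int_0^1\rho_1^0\ge\alpha^{-1/2}. \tag{5.3}$$

**Lemma 5.1.** *There are $\alpha$ and $\lambda$ such that, for large $\kappa$, the function $b_2^0$ has exactly one critical point $x_*$. It is a nondegenerate maximum. As $\kappa\to\infty$, $x_*$ tends to a positive limit and $1-G_2/(2Y_2)\to0$ at $x_*$.*

*Proof.* Let $x_0=\sqrt{1/4-\alpha}$. The number $c(x_0)-3x_0$ tends to $-\frac12$ as $\alpha\to0$, and it is positive for $\alpha$ near $\frac14$. Choose $\alpha$ so that it vanishes, and put
$$\lambda=1/\beta_1^0(x_0),\qquad Z=1+\lambda\beta_1^0,\qquad S=Y_1'Z-Y_1Z'.$$
Then $S'=2-\lambda\beta_1^0(Y_1^{-1}-2)$. Since $Y_1(x_0)=\frac14$, $Z(x_0)=2$ and $Z'(x_0)=16x_0$, we have $S(x_0)=S'(x_0)=0$.

On $\{Y_1<\frac12\}$, the logarithmic derivative of $\beta_1^0(Y_1^{-1}-2)$ is
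$$\frac1{Y_1}\Big(c-x\,\frac{1+2Y_1}{1-2Y_1}\Big).$$
The bracket is strictly decreasing and vanishes at $x_0$. Hence $S'>0$ except at $x_0$.

Direct computation gives
$$Y_2=Y_1+\kappa Z,\qquad G_2-2Y_2=1-2Y_1-\kappa S',\qquad V_2=\frac{Z''}Z+\frac1{ZY_2^2}.$$
Put $U=Z^2\rho_2^0-ZZ'$. It vanishes at $-\infty$, and it is positive because $(U\beta_2^0/Z)'=\beta_2^0/Y_2^2$. Moreover
$$U'=\frac Z{Y_2^2}-\frac{U^2}{Z^2},\qquad\frac{(b_2^0)'}{b_2^0}=\frac U{Z^2}-\frac S{ZY_2}.$$

For $x\le0$ we have $Z/Y_2^2\asymp(x^2+\kappa)^{-2}$. For $x\ge0$ we have $Z\asymp\langle x\rangle$ and $Z/Y_2^2\asymp\langle x\rangle^{-1}(\langle x\rangle+\kappa)^{-2}$. Therefore $U\le C(|x|+\sqrt\kappa)^{-3}$ for $x\le0$, and $U\le C\kappa^{-3/2}$ everywhere. It follows that $\int U^2/Z^2=O(\kappa^{-5/2})$, and so $U\asymp\kappa^{-3/2}$ for $x\ge0$.

At a critical point $S=UY_2/Z>0$. Thus $x>x_0$ and $S\asymp\kappa^{-3/2}(\langle x\rangle+\kappa)$. Since $S$ is increasing and grows quadratically, all critical points tend to $x_0$ as $\kappa\to\infty$, and $S\asymp\kappa^{-1/2}$ at them.

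By analyticity, $S'\ge S$ just to the right of $x_0$. Hence $\kappa S'\to\infty$ and $S'\to0$ at the critical points. By (5.1), each of them is a nondegenerate maximum, and $(2Y_2-G_2)/Y_2\to0$ there. As $b_2^0$ vanishes at $\pm\infty$, there is exactly one. ∎

We now fix the parameters and a final index $j$.

- In case (I), $j=1$, $\alpha=\varepsilon^{2c_0}$ and $N=1/\alpha$.
- In case (II), $j=2$ and $\alpha,\lambda$ are given by Lemma 5.1. The number $\kappa$ is large in terms of $\delta_*$, and $N$ is large in terms of $\kappa$.

We write $O_N(Z)$ for a quantity bounded by $N^CZ$. If $c_0$ and the thresholds are small, then $\varepsilon\le N^{-C}$ for any prescribed $C$. Also $N\le1/\varepsilon=O_K(1)$, so the exponents below do not depend on $\kappa$.

By (5.2) and the formulas in the proof above, the following hold for $i\le j$. The functions $Y_i\langle x\rangle^{-2}$, $G_i$ and $V_i\langle x\rangle^4$ lie between $N^{-C}$ and $N^C$. Further,
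$$0<\rho_i^0=O_N(\langle x\rangle^{-3})\ \ (x\le1),\qquad\rho_i^0=\frac1x+O(x^{-2})\ \ (x\ge\tfrac12), \tag{5.4}$$
where the last constant is absolute in case (I) and depends only on $\kappa$ in case (II). Finally,
$$(x_*-x)\,\frac{(b_j^0)'}{b_j^0}\ge N^{-C}\,\frac{(x-x_*)^2}{\langle x\rangle^2}. \tag{5.5}$$

### 5.2 Finding the New Waves

Translate $t$ so that $t_*=0$. The numbers $A_0,\gamma_0,r_0,\nu_0$ are the values at $t=0$. Put
$$\delta=1-b,\quad x=\frac t\tau,\quad h=\frac{\varepsilon\gamma_0\tau^2}{A_0},\quad\eta=\frac{\varepsilon h}{\nu_0},\quad m_1=\frac{1-h\alpha}{1+\eta r_0}.$$
By (3.2), $\delta=hx^2+O_K(|t|^3)$, and this expansion can be differentiated twice. We choose
$$\Lambda_1=\frac1\eta,\qquad e^1=e-m_1\eta f,\qquad\Lambda_2=\frac\lambda{h\eta},\qquad e^2=e^1+h\kappa\eta f .$$
By (3.3), the normal component of $F_ie^i$ is $y_i=\Theta_iy$, where
$$\Theta_0=b+\eta(r-i\nu),\qquad\Theta_1=1-m_1\Theta_0,\qquad\Theta_2=(1+\kappa\lambda b_1)\Theta_1+h\kappa\Theta_0 .$$
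With $\varphi_i=\arg\Theta_i$, the coefficients belonging to $y_i$ are
$$A_i=|\Theta_i|^2A,\qquad Q_i+i\gamma_i=\overline{\Theta_i}\,(Q+i\gamma),\qquad\varpi_i=|\Theta_i|^2(\varpi+A\varphi_i'). \tag{5.6}$$

Let $\mathcal Lu=(Au')'-Qu$, and write $b_i=h\,b\,\beta_i/|\Theta_i|$. The equation $(A_ib_i')'=Q_ib_i$ becomes
$$(Ab^2\beta_i')'=Ab^2\mathcal V_i\beta_i,\qquad\mathcal V_i=\frac{\gamma\operatorname{Im}\Theta_i}{A|\Theta_i|^2}+\operatorname{Re}\frac{\mathcal L(\Theta_i-1)}{A\Theta_i}+(\varphi_i')^2. \tag{5.7}$$
To see this, use $\mathcal L(b\beta)=(Ab^2\beta')'/b$ and $\operatorname{Re}\big((A\Theta')'/\Theta\big)=(A|\Theta|')'/|\Theta|-A(\varphi')^2$.

We take $\beta_i=1$ and $\beta_i'=0$ at the left end of the interval, and put $\rho_i=\beta_i'/\beta_i$. At the end, $b_j$ will be divided by its maximum.

### 5.3 Estimates

Let $t_1=\tau^{1/4}$. We call $|t|\le t_1$ the *inner* region and $|t|\ge t_1$ the *outer* region. In the inner region, every error $O_K(|t|+\tau)$ is smaller than $\varepsilon$.

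We claim that in the inner region
$$\begin{gathered}\frac{\Theta_i}{hY_i},\ \ \frac{\operatorname{Im}\Theta_i}{h\varepsilon G_i},\ \ \frac{\tau^2\mathcal V_i}{V_i}\ =1+O_N(\varepsilon),\\ \frac{\partial_x\Theta_i}{\Theta_i}=\frac{\partial_xY_i}{Y_i}+O_N\Big(\frac\varepsilon{\langle x\rangle}\Big),\qquad\partial_x\varphi_i=O_N\Big(\frac\varepsilon{\langle x\rangle^3}\Big),\end{gathered}\tag{5.8}$$
and that in the outer region
$$\frac{\Theta_i}\delta-1,\ \ t\Big(\frac{\Theta_i}\delta\Big)'=O_K(\tau^{1/2}),\qquad\varphi_i'=O_K\Big(\frac{\tau^2}{|t|^3}\Big),\qquad\mathcal V_i=O_K\Big(\frac{\tau^2}{t^4}\Big). \tag{5.9}$$

**The claim for $i=1$.** We have
$$\Theta_1=h\alpha+m_1\big(\delta-\eta(r-r_0)+i\eta\nu\big).$$
In the inner region, the real and imaginary parts are $hY_1$ and $h\varepsilon$, up to factors $1+O_K(|t|+\tau)$. In the outer region, $\Theta_1=\delta+O_K(\tau^2)$ in $C^2$, and $\delta\ge t^2/K$.

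For $l\le2$ this gives $\partial_x^l\varphi_1=O_N(\varepsilon\langle x\rangle^{-2-l})$ in the inner region and $\partial_t^l\varphi_1=O_K(\tau^2|t|^{-2-l})$ in the outer region. Since $\mathcal Lb=0$, we also have $\mathcal L(\Theta_1-1)=O_K(\tau^2)$. Now (5.8) and (5.9) follow, the first term of $\mathcal V_1$ being the main one.

**Consequences of the claim.** We drop the index $i$. The Riccati equation for $\rho$ is
$$(Ab^2\rho)'=Ab^2(\mathcal V-\rho^2).$$
The integral of $|\mathcal V|$ over the outer region is $O_K(\tau^{5/4})$. By (W1), $|\rho(t)|=O_K\big(\int^t(|\mathcal V|+\rho^2)\big)$. A continuity argument gives
$$\rho=O_K(\tau^{5/4})\qquad(t\le-t_1). \tag{5.10}$$

In the inner region, $\hat\rho=\tau Ab^2\rho/A_0$ satisfies
$$\partial_x\hat\rho+(1+\epsilon_1)\hat\rho^2=(1+\epsilon_2)V,\qquad|\epsilon_1|,|\epsilon_2|\le\epsilon_0=N^C\varepsilon .$$
Let $E=K^C\tau^{9/4}$, and note that $E^2\le\epsilon_0V$ there. Then $(1+4\epsilon_0)\rho^0+E$ is a supersolution and $(1-4\epsilon_0)\rho^0-E$ is a subsolution. By (5.4) and (5.10), they enclose $\hat\rho$ at $t=-t_1$. Therefore
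$$\tau\rho=(1+O_N(\varepsilon))\rho^0+O_K(\tau^{9/4})\qquad(|t|\le t_1). \tag{5.11}$$
In particular, by (5.4),
$$N^{-C}\tau^{-5/8}\le\beta(t_1)/\beta(\tau)\le N^C\tau^{-7/8}. \tag{5.12}$$

Put $\mathcal I_1=1/(Ab^2\rho)(t_1)$, so that $\mathcal I_1\ge K^{-C}t_1$. For $t\ge t_1$ we have
$$-O_K(\tau^{5/4})\le\rho\le\frac{\mathcal I'}{\mathcal I_1+\mathcal I-\mathcal I(t_1)}+O_K(\tau^{5/4}). \tag{5.13}$$
For the lower bound, compare with the solution that vanishes at $t_1$, which obeys the bound in (5.10). For the upper bound, note that $(\mathcal I_1+\mathcal I-\mathcal I(t_1))^{-1}+\int_{t_1}^tAb^2|\mathcal V|$ is a supersolution of the equation for $Ab^2\rho$.

Thus $\beta$ is positive, and $\beta(s)\le2\beta(t)$ for $s\le t$. Integrating (5.13) gives $\beta(t)=O_K(\beta(t_1)\,t/t_1)$ for $t\ge t_1$. Together with (5.9), (5.10) and (5.12), this gives in the outer region
$$\frac{b_i}{b_i(\tau)}=O_K(\tau^{1/2}),\qquad\frac{b_i'}{b_i}=O_K(|t|^{-1}). \tag{5.14}$$
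In the inner region, (5.8) and (5.11) give
$$\frac{\partial_xb_i}{b_i}=\frac{\partial_xb_i^0}{b_i^0}+O_N\Big(\frac\varepsilon{\langle x\rangle}\Big). \tag{5.15}$$

**The claim for $i=2$.** Here $\alpha$ is fixed. Integrating (5.11) gives $b_1=b_1^0\,(2\langle x\rangle)^{O_N(\varepsilon)}$. Since $b_1^0=O(\langle x\rangle^{-1})$, it follows that
$$b_1-b_1^0=O_N(\varepsilon),\qquad\partial_x(b_1-b_1^0)=O_N(\varepsilon/\langle x\rangle)$$
in the inner region. With (5.14), this proves the assertions about $\Theta_2$ and $\varphi_2$.

For the potential we have $\mathcal L(\Theta_2-1)=\kappa\lambda\mathcal L(b_1\Theta_1)+O_K(\tau^2)$. Since $b_1\Theta_1=hb\beta_1e^{i\varphi_1}$,
$$\frac{\mathcal L(b_1\Theta_1)}{Ab_1\Theta_1}=\mathcal V_1-(\varphi_1')^2+i\varphi_1''+i\varphi_1'\Big(2\rho_1+\frac{(Ab^2)'}{Ab^2}\Big).$$
This is $\tau^{-2}V_1(1+O_N(\varepsilon))$ in the inner region and $O_K(\tau^2t^{-4})$ in the outer region. Because $\partial_x^2Y_2-2=\kappa\lambda b_1^0Y_1V_1$, the claim follows. Hence (5.10)–(5.15) hold for $i=2$ as well.

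### 5.4 Verification of the Wave Conditions

**Bounds.** We have $\tau^3\le|\Theta_i|\le K^C$, and $\beta_i$ is increasing up to a factor two. With (5.14) and (5.15), this gives (W1) with the constant $\tau^{-C}$. Higher derivatives are bounded using (3.2). Condition (W3) holds because $\varphi_i=O_K(\tau^{1/2})$ at the outflow end.

For $t\le0$ we have $b_i=O_K(\beta_i(0)\,b)$, while $b_i(\tau)\ge N^{-C}\beta_i(\tau)$. In case (II), $\beta_i(0)=O_N(1)$. In case (I), (5.3) and (5.11) give $\beta_1(0)/\beta_1(\tau)\le\exp(-\frac12\varepsilon^{-c_0})$. These are the required upstream bounds.

**The peak.** By (5.5) and (5.15), $b_j$ increases and then decreases in the inner region, except possibly where $x-x_*=O_N(\varepsilon)$. Near $x_*$, (5.6) gives
$$Q_j=h\varepsilon\gamma_0\big(G_j-2Y_j+O_N(\varepsilon)\big)\le-\tau^3,\qquad\gamma_j=h\gamma_0Y_j(1+O_N(\varepsilon)).$$
So there is exactly one critical point $\tilde t$ in the inner region. By (5.14) it is the global maximum.

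After normalization, (P1) holds with the constant $\tau^{-C}$. Near $\tilde t$ this follows from the bound on $Q_j$. It extends to the inner region by monotonicity, and to the outer region by (5.14). The new tilt is
$$\varepsilon\Big(1-\frac{G_j}{2Y_j}(x_*)+O_N(\varepsilon)\Big),$$
which is as required by (5.3) and Lemma 5.1.

**The new function $\chi$.** Denote it by $\chi_j$. Up to a constant factor, $\mathcal I_j'=(Ab^2\beta_j^2)^{-1}$. In the inner region this is decreasing up to a bounded factor, so $\mathcal I_j'/\mathcal I_j\le C/(t-\tilde t)$. Also $1-b_j=O_N(\min(1,(t-\tilde t)/\tau))$. Hence $\chi_j=O_N(1/(\tau\langle x\rangle))$ there.

For $t\ge t_1$ we have $\mathcal I_j\ge K^{-C}\tau\beta_j(\tau)^{-2}$ and $\mathcal I_j'=O_K(\beta_j(t_1)^{-2})$. By (5.12), $\chi_j=O_K(\tau^{1/4})$ there.

**Admissibility.** Let $\sigma=b_i'/b_i$, or let $i=j$, $t>\tilde t$ and $\sigma=b_j'/b_j+\chi_j$. By (5.6),
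$$\frac{\gamma_i-2\varpi_i\sigma}{|\Theta_i|}=\gamma\cos\varphi_i-Q\sin\varphi_i-2(\varpi+A\varphi_i')\,|\Theta_i|\sigma. \tag{5.16}$$
The estimates above give $|\Theta_i|\sigma=O_K(|t|+\tau)$. The term $A\varphi_i'|\Theta_i|\sigma$ is $O_N(\varepsilon^2\gamma_0)$ in the inner region and $O_K(\tau)$ in the outer region. So (5.16) is at least $\gamma_0/2$ for $|t|\le\tau^{1/8}$.

For $|t|\ge\tau^{1/8}$,
$$|\Theta_i|\sigma=\delta\Big(\frac{b'}b+\rho_i-\frac{\delta'}\delta\Big)+O_K(\tau^{1/4})=\frac{b'}b+\delta\rho_i+O_K(\tau^{1/4}).$$
By (5.10) and (5.13), $\delta\rho_i$ is within $O_K(\tau^{1/8})$ of $0$ when $t<0$, and of the interval $[0,\chi]$ when $t>0$. By (W2) and (P2), $|\Theta_i|\sigma$ is therefore within $O_K(\tau^{1/8})$ of an admissible slope for $y$. Hence (5.16) is at least $1/(2K)$.

The condition at the outflow end follows in the same way from $|y_i||\sigma|=|y|\,|\Theta_i||\sigma|$. This proves (W2) and (P2), and with them Theorem 3.7. ∎

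## 6 Base Flow

**Proposition 6.1.** *Let $0<\varepsilon_0<1$. Arbitrarily close to the identity in $C^\infty$ there is a flow with the following property. For suitable $e$ with $\partial_eB(a_*)=1$, suitable $\mathbf n_0$, and all large $K$, it is a $K$-flow and has a $K$-wave with a peak of tilt at most $2\varepsilon_0$.*

*Proof.* The field
$$\xi=\Big(\frac{\sin\pi a_1}\pi,\ \ \pi e^{\pi t}\sin\pi a_2,\ \ (L-t)\cos\pi a_1+\pi(e^{\pi L}-e^{\pi t})\cos\pi a_2\Big)$$
has the required symmetries and satisfies $\operatorname{div}\xi=0$, $\operatorname{curl}\xi''=0$ and $\xi_3(\cdot,L)=0$. So $\mathrm{id}+\varrho\xi$ has residual $O(\varrho^2)$. For small $\varrho>0$, Lemma 4.2 with $K=2$ gives a flow
$$X=\mathrm{id}+\varrho\xi+O(\varrho^{3/2})$$
in every $C^l$. It is a $K$-flow for large $K$.

By (2.3), $\nabla_aB(a_*)=\pi\varrho(1,0)+o(\varrho)$. Take $e$ parallel to $(1,-2\varepsilon_0)$ with $\partial_eB(a_*)=1$. As $\varrho\to0$,
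$$A\asymp\varrho^{-2},\qquad\varpi=O(\varrho^{-1}),\qquad\gamma\to2\pi^2e^{\pi t},\qquad Q\to-4\pi^2\varepsilon_0e^{\pi t}.$$

Let $b$ solve (3.2) with $b(L/2)=1$ and $b'(L/2)=0$. Then $b-1$, $b'$ and $\chi$ are $O(\varrho^2)$, which gives (W1), (W2) and (P2) for large $K$. Since $Q<0$ on $I$, (P1) holds as well, and the tilt tends to $\varepsilon_0$.

Finally, put $\mathbf n_0=\hat{\mathbf n}(L)$, so that (W3) holds. Its third component is
$$\frac{(y\times v)_3}{|y||v|}=\frac{\pi^2e^{\pi L}\varrho}{\sqrt{1+4\varepsilon_0^2}}+o(\varrho),$$
which is small and positive. ∎
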